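\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[The critical dimension for partial regularity]{Seven is the critical dimension for partial regularity of the stationary Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study suitable weak solutions of the stationary Navier--Stokes equations in dimension $n$. For $5\le n\le7$ we prove that, up to a $C^1$ boundary, the singular set has zero Hausdorff measure for the gauge $r^{n-4}|\log r|^\alpha$, for every $\alpha<2$. For $n\ge8$ we construct local suitable weak solutions, with forces of any prescribed finite smoothness, whose singular sets have positive Lebesgue measure.
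\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the stationary incompressible Navier--Stokes equations
\begin{equation}\label{ns}
u\cdot\nabla u-\Delta u+\nabla p=f,\qquad \nabla\cdot u=0
\end{equation}
in a domain $\Omega\subset\bR^n$, $n\ge5$, with $C^1$ boundary, under the no-slip condition. We ask in which dimensions the singular set of a solution has to be small.

Let $\cO\subset\bR^n$ be open. A pair $(u,p)$ is a \emph{suitable weak solution} in $\Omega\cap\cO$ if $u\in H^1\cap L_3$ and $p\in L_{3/2}$ there, $u=0$ on $\partial\Omega\cap\cO$, \eqref{ns} holds in distributions, and
\begin{equation}\label{lei}
2\int_\Omega|\nabla u|^2\psi\,dx\le\int_\Omega\big(|u|^2\Delta\psi+(|u|^2+2p)u\cdot\nabla\psi+2f\cdot u\,\psi\big)\,dx
\end{equation}
for all nonnegative $\psi\in C_0^\infty(\cO)$. The condition $u\in L_3$ gives a meaning to \eqref{lei}, and is locally automatic for $n\le6$. A point of $\bar\Omega\cap\cO$ is \emph{regular} if $u$ is H\"older continuous near it. The remaining points form the singular set $S$.

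Partial regularity of suitable weak solutions goes back to Caffarelli, Kohn, and Nirenberg \cite{CKN}, who built on work of Scheffer for the 3D evolution problem. For \eqref{ns}, the equality $\cH^{n-4}(S)=0$ is due to Struwe \cite{St} for $n=5$ and to Dong and Strain \cite{DS} for $n=6$. It was carried to the boundary by Kang \cite{Ka} for $n=5$, and by Dong and Gu \cite{DG} for $n=6$, $C^2$ domains and $f\in L_6$. Dong and Gu also treated the 4D evolution problem. They left open the stationary case $n\ge7$ and the time-dependent case $n\ge5$, which they regarded as out of reach of the existing methods.

Later work on suitable weak solutions of \eqref{ns} has, as far as we know, stayed in dimensions five and six; see the account in \cite{WY}. Further regularity criteria were found by Liu and Wang \cite{LiuW}, Cui \cite{Cui}, and Li and Wang \cite{LW}. Recently Li and Yu \cite{LiYu} showed that for $n=5$ and $f=0$ the interior singular set has locally zero one-dimensional Minkowski content. Logarithmic gains in the gauge are known for the 3D evolution problem: after Choe and Lewis \cite{CL}, Lei and Ren \cite{LR} reached $r|\log r|$, with a further iterated logarithm.

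A separate question is whether some regular solution exists. Frehse and R\r{u}\v{z}i\v{c}ka constructed solutions that are regular in the interior of bounded domains for $n=5,6$ (see \cite{FR}), and Wu \cite{Wu} constructed partially regular solutions for $n=6$ by means of defect measures. On $\bR^n$ and on the torus regular solutions are now known to exist in every dimension, see \cite{LY,WY}, but those results do not cover domains with boundary.

We now state our results. The first is a pair of $\varepsilon$-regularity criteria. The scale-invariant quantities and the notion of a flat ball are defined in Section \ref{not2}.

\begin{theorem}\label{thm1}
Let $5\le n\le7$ and $q>n/2$. There is $\varepsilon_0=\varepsilon_0(n,q)>0$ with the following property. Let $(u,p)$ be a suitable weak solution in $\Omega\cap\cO$ with $f\in L_q$. Then $x\in\bar\Omega\cap\cO$ is regular if either
\begin{enumerate}
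\item[(i)] $\limsup_{r\to0}E(r,x)\le\varepsilon_0$, or
\item[(ii)] $(C+D+F)(r,x)\le\varepsilon_0$ for some $\varepsilon_0$-flat ball $B(x,r)\subset\cO$.
\end{enumerate}
\end{theorem}

Write $\cH^{n-4,\alpha}$ for the Hausdorff measure with gauge $r^{n-4}|\log r|^\alpha$. Our main theorem is the following.

\begin{theorem}\label{thm2}
Let $5\le n\le7$, and let $(u,p)$ be a suitable weak solution in $\Omega\cap\cO$ with $f\in L_q$, $q>n/2$. Then its singular set, boundary points included, satisfies $\cH^{n-4,\alpha}(S)=0$ for all $0\le\alpha<2$.
\end{theorem}

For $n=7$ even the case $\alpha=0$ appears to be new. For $n=6$ the theorem improves \cite[Theorem 1.6]{DG} in the gauge, the boundary, and the force. For $n=5$ it neither contains nor is contained in the Minkowski statement of \cite{LiYu}.

The energy estimate does not control $\|u\|_{L_3}$ when $n=7$, so it does not by itself produce suitable weak solutions. The next result needs no such bound.

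\begin{theorem}\label{thm3}
Let $5\le n\le7$, let $\Omega$ be a bounded $C^1$ domain, and let $f\in L_q(\Omega)$, $q>n/2$. Then \eqref{ns} has a weak solution $u\in H_0^1(\Omega)$ whose singular set in $\bar\Omega$ satisfies $\cH^{n-4,\alpha}(S)=0$ for all $0\le\alpha<2$.
\end{theorem}

Theorems \ref{thm1} and \ref{thm2} fail in every higher dimension. Let $B^6$ be the unit ball of $\bR^6$. In the time-dependent case, suitability means that $u\in L_\infty(L_2)\cap L_2(H^1)\cap L_3$, $p\in L_{3/2}$, the equations hold with $u_t$ added, and \eqref{lei} holds in space-time with $\psi_t+\Delta\psi$ in place of $\Delta\psi$.

\begin{theorem}\label{thm4}
Let $l\in\mathbb N$ and $\varepsilon>0$, and let $K\subset[0,1)$ be a nonempty compact set with empty interior.
\begin{enumerate}
\item[(i)] Let $n\ge8$. There is a suitable weak solution of \eqref{ns} in $\cO=(1,2)\times(-1,1)\times B^6\times(-1,1)^{n-8}$, vanishing for $x_2\le0$, with
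\begin{equation}\label{small}
\|f\|_{C^l}+\int\big(|\nabla u|^2+|u|^3+|p|^{3/2}\big)\le\varepsilon,
\end{equation}
such that $u$ is essentially unbounded near every point with $x_2\in K$. At each such point $E(r)+C(r)+D(r)=O(r^j)$ for all $j$.
\item[(ii)] Let $n\ge7$. There is a suitable weak solution of the time-dependent equations for $x\in(1,2)\times B^6\times(-1,1)^{n-7}$ and $|t|<1$, vanishing for $t\le0$ and satisfying \eqref{small}, such that $u$ is essentially unbounded near every point with $t\in K$.
\end{enumerate}
In both cases the local energy inequality is an equality.
\end{theorem}

If $|K|>0$, these singular sets have positive Lebesgue measure. If $0\in K$, then (i) also gives a solution in $\{x_2>0\}\cap\cO$ that satisfies the no-slip condition on $\{x_2=0\}$ and is singular at every point of that wall.

The obstacle in dimension seven is that $H^1$ does not embed in $L_3$. However, the cubic term in \eqref{lei} is a flux, which only has to be controlled on suitably chosen spheres, and $H^1$ does embed in $L_3$ on a six-dimensional sphere. Gaining a dimension in this way is a known device for scalar equations; see \cite{FR,BS} and especially Albritton and Dong \cite{AD}, who also study its limits. The main point here is to control the pressure on the same spheres, up to the boundary. We do so by a pointwise estimate in the manner of Hedberg \cite{He}, after a local splitting of the pressure related to that of Wolf \cite{Wo}. Compactness in the style of Lin \cite{Lin} then gives decay. For the logarithm we follow the idea of \cite{CL,LR} that different scales should be charged to disjoint parts of the dissipation. We define these parts through an intrinsic length attached to each point.

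The examples come from a heuristic count. A jet of width $\rho$ and speed $\rho^{-2}$ travels a unit distance before viscosity stops it, and it dissipates an amount $\rho^{n-7}$. For $n=7$ we find an explicit boundary-layer jet, of the similarity type introduced by Schlichting \cite{Sch}, whose profile is the Aubin--Talenti bubble. One more variable, spatial or temporal, allows us to switch the jet on and off by letting $\rho$ tend to zero.

These examples are local: fluid enters through the face $x_1=2$. They do not decide partial regularity for $n\ge8$ when the no-slip condition is imposed on the whole boundary of a bounded domain. We also do not improve the 4D time-dependent theorem of \cite{DG}, and we leave the time-dependent cases $n=5,6$ open.

Section \ref{sec2} proves Theorems \ref{thm1}--\ref{thm3}, and Section \ref{sec3} proves Theorem \ref{thm4}. Each starts with notation and proceeds in three steps. A lemma on ordinary differential equations is proved in the Appendix.

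\section{Dimensions five, six, and seven}\label{sec2}
\subsection{Notation and Settings}\label{not2}
In this section $5\le n\le7$ and $q>n/2$. Unless stated otherwise, constants $N$ depend only on $n$ and $q$. We extend $u$ and $f$ by zero outside $\Omega$, so that $u\in H^1(\cO)$ is divergence free. When the center $x\in\bar\Omega$ is fixed we write $B(r)=B(x,r)$, and $[u]_r$ is the mean of $u$ over $B(r)$. With $[p]_r$ the mean of $p$ over $\Omega\cap B(r)$, put
\begin{align*}
E(r)&=r^{4-n}\int_{B(r)}|\nabla u|^2,& A(r)&=r^{2-n}\int_{B(r)}|u-[u]_r|^2,\\
C(r)&=r^{3-n}\int_{B(r)}|u|^3,& D(r)&=r^{3-n}\int_{\Omega\cap B(r)}|p-[p]_r|^{3/2},\\
M(r)&=r^2|[u]_r|^2,& F(r)&=r^{6-2n/q}\|f\|^2_{L_q(B(r))}.
\end{align*}
These are invariant under the Navier--Stokes scaling. We write $E(r,x)$, and so on, to show the center.

A ball $B$ centered in $\bar\Omega$ is \emph{$\varepsilon$-flat} if $B\subset\Omega$, or if in some orthonormal coordinates $\Omega\cap B=\{y\in B:y_n>\varphi(y')\}$ with $\varphi$ of Lipschitz constant at most $\varepsilon$. Flatness passes to sub-balls. For each $\varepsilon$, all sufficiently small balls with centers in a compact subset of $\bar\Omega$ are $\varepsilon$-flat. If $B(16r)$ is $\frac1{20}$-flat, then $\Omega\cap B(2r)$ is star-shaped with respect to $B(x+re_n,r/4)$, and
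\begin{equation}\label{dich}
\text{either}\quad B(2r)\subset\Omega\quad\text{or}\quad|B(4r)\setminus\Omega|\ge r^n/N.
\end{equation}

We use Bogovski\u\i's operator in the following form; see \cite[Lemma III.3.1 and its proof]{Ga}.

\begin{lemma}\label{bog}
Let $\omega\subset B(2r)$ be a domain that is star-shaped with respect to a ball of radius $r/4$. There is a kernel with $|k(y',y)|\le N|y-y'|^{1-n}$ such that, for $g\in C_0^\infty(\omega)$ of mean zero, the field $\mathcal Bg=\int_\omega k(\cdot,y)g(y)\,dy$ lies in $C_0^\infty(\omega)$ and satisfies $\nabla\cdot\mathcal Bg=g$ and $\|\nabla\mathcal Bg\|_{L_2}\le N\|g\|_{L_2}$.
\end{lemma}

To prove Theorems \ref{thm2} and \ref{thm3} together, we include Leray's regularization. Let $u^\delta$ be the standard mollification of $u$ at scale $\delta>0$, and let $u^0=u$. A \emph{$0$-solution} is a suitable weak solution. For $\delta>0$, bounded $\Omega$ and $\cO=\bR^n$, a \emph{$\delta$-solution} is a weak solution $(u,p)\in H_0^1(\Omega)\times L_2(\Omega)$ of
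\[
u^\delta\cdot\nabla u-\Delta u+\nabla p=f,\qquad\nabla\cdot u=0 .
\]
Every $\delta$-solution, $\delta\ge0$, satisfies
\begin{multline}\label{lei2}
\int|\nabla u|^2\psi\le\int\Big(-\tfrac12\nabla|u-b|^2+\tfrac12|u-b|^2u^\delta+(p-c)(u-b)\Big)\cdot\nabla\psi\\
+\int f\cdot(u-b)\psi
\end{multline}
for nonnegative $\psi\in C_0^\infty(\cO)$, any constant $c$, and $b=0$. This is \eqref{lei} if $\delta=0$, and follows by testing with $u\psi$ if $\delta>0$. When $\psi$ is supported in $\Omega$, subtracting the equation tested with $b\psi$ gives \eqref{lei2} for every constant vector $b$. By approximation, $\psi$ may be Lipschitz.

Finally, let $\kappa=2n/(n+1)<2$. Its H\"older conjugate $\kappa'=2n/(n-1)$ is also its Sobolev exponent. Set
\[
a(y,\rho)=\Big(\fint_{B(y,\rho)}|\nabla u|^\kappa\Big)^{1/\kappa}.
\]

\subsection{The proof}
\subsubsection{Step 1.} We estimate the energy flux through well-chosen spheres.

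\begin{lemma}\label{flux}
Let $(u,p)$ be a $\delta$-solution, let $B(16r)\subset\cO$ be $\frac1{20}$-flat, and let $\delta\le r$. Put $\bar u=[u]_{4r}$. Let $b=\bar u$ if $B(2r)\subset\Omega$, and $b=0$ otherwise. For $y\in B(2r)$ define
\[
w(y)=\int_0^{12r}a(y,\rho)\,d\rho,\qquad m(y)=\sup_{\rho<12r}a(y,\rho).
\]
Then there is a measurable set $G\subset B(2r)$ such that, with $E=E(16r)$ and $F=F(16r)$,
\begin{equation}\label{hed}
|u-b|\le Nw,\quad w\le12rm,\quad w^3\le NrE^{1/2}m^2\quad\text{a.e. on }G,
\end{equation}
and
\begin{multline}\label{fluxineq}
E(r)\le N(E+F)^{1/2}\Big(r^{2-n}\int_G|u-b|^2\Big)^{1/2}+N(EF)^{1/2}\\
+Nr^{3-n}\int_G(|\bar u|+w)w^2 .
\end{multline}
\end{lemma}

\begin{proof}
\emph{The velocity.} Let $y\in B(2r)$. Note that $\rho\,a(y,\rho)\le N\int_\rho^{2\rho}a(y,\sigma)\,d\sigma$ and $B(4r)\subset B(y,6r)$. Applying the Sobolev--Poincar\'e inequality on the balls $B(y,6r2^{-j})$ and summing, we get
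\begin{equation}\label{avg}
\Big(\fint_{B(y,\rho)}|u-\bar u|^{\kappa'}\Big)^{1/\kappa'}\le Nw(y),\qquad0<\rho\le6r.
\end{equation}
The same bound holds for $u^\delta$ when $\rho\le4r$. For $\rho\ge\delta$ this follows from Young's inequality and \eqref{avg} on $B(y,\rho+\delta)$. For $\rho<\delta$ we use that $|u^\delta-\bar u|\le N\fint_{B(y,2\delta)}|u-\bar u|$ on $B(y,\rho)$. If $B(2r)\not\subset\Omega$, then \eqref{dich} gives $|\bar u|\le N\fint_{B(4r)}|u-\bar u|\le Nw(y)$. Hence in both cases
\begin{equation}\label{vel}
|u-b|\le Nw,\quad|u^\delta|\le N(|\bar u|+w)\quad\text{a.e. in }B(2r),
\end{equation}
and
\begin{equation}\label{poin}
r^{2-n}\int_{B(4r)}|u-b|^2\le NA(4r)\le NE.
\end{equation}

\emph{The pressure.} Apply Lemma \ref{bog} in $\omega=\Omega\cap B(2r)$, and let
\[
p_1(y)=\int_\omega k(y',y)\cdot(u^\delta\cdot\nabla u)(y')\,dy' .
\]
Testing the equation with $\mathcal Bg$ gives
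\[
\int_\omega(p-p_1)g=\int_\omega(\nabla u:\nabla\mathcal Bg-f\cdot\mathcal Bg)
\]
for all $g\in C_0^\infty(\omega)$ of mean zero. Thus $p=p_1+p_2+c$ in $\omega$, where $c$ is a constant and
\begin{equation}\label{p2}
\|p_2\|_{L_2(\omega)}\le N\|\nabla u\|_{L_2(\omega)}+Nr\|f\|_{L_2(\omega)}.
\end{equation}
With $\rho_j=4r2^{-j}$, H\"older's inequality and \eqref{avg} for $u^\delta$ give
\begin{equation}\label{p1}
|p_1(y)|\le N\sum_{j\ge0}\rho_j\fint_{B(y,\rho_j)}|u^\delta||\nabla u|\le N\big(|\bar u|+w(y)\big)w(y).
\end{equation}

\emph{The spheres.} Let $\mu$ be the image of the measure $|\nabla u|^2\,dy$ on $B(16r)$ under $y\mapsto|y-x|$. By the weak type $(1,1)$ maximal inequality on the line, there is a measurable set $I\subset(r,2r)$ with $|I|\ge r/2$ such that
\[
\mu\big((\sigma-\rho,\sigma+\rho)\big)\le N\mu(\bR)\rho/r\qquad\text{for all }\sigma\in I,\ \rho>0.
\]
Let $G=\{y:|y-x|\in I\}$. For $y\in G$ and $\rho<12r$ we obtain
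\[
a(y,\rho)^2\le NEr^{-4}(r/\rho)^{n-1}\le NEr^2\rho^{-6}.
\]
This is the only place where $n\le7$ is used. It follows that
\[
w(y)\le\int_0^\infty\min\{m(y),NrE^{1/2}\rho^{-3}\}\,d\rho\le N(rE^{1/2})^{1/3}m(y)^{2/3},
\]
which completes the proof of \eqref{hed}.

Now take $\psi(y)=|I\cap(|y-x|,\infty)|/|I|$ in \eqref{lei2}. This function equals one on $B(r)$, vanishes outside $B(2r)$, and satisfies $|\nabla\psi|\le2r^{-1}1_G$. By \eqref{vel} and \eqref{p1},
\[
\int_{B(r)}|\nabla u|^2\le\frac Nr\int_{G\cap\Omega}|u-b|(|\nabla u|+|p_2|)+\int_{B(2r)}|f||u-b|+\frac Nr\int_G(|\bar u|+w)w^2 .
\]
The Cauchy--Schwarz inequality, \eqref{poin} and \eqref{p2} give \eqref{fluxineq}.
\end{proof}

Since $2/\kappa>1$, the maximal theorem gives $\int_{B(2r)}m^2\le N\int_{B(16r)}|\nabla u|^2$. Also $r^2|\bar u|^2\le N(E+M)(16r)$ by Poincar\'e's inequality. So \eqref{hed}, \eqref{fluxineq} and \eqref{poin} imply the Caccioppoli inequality
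\begin{equation}\label{cacc}
E(r)\le N(E+F)^{1/2}\big(A(4r)+F\big)^{1/2}+N(E+M)^{1/2}E,
\end{equation}
where $E$, $F$, $M$ on the right are taken at radius $16r$.

\subsubsection{Step 2.} We derive decay of $E$ from \eqref{cacc}.

\begin{lemma}\label{decay}
There are $\gamma\in(0,\frac1{16}]$ and $\varepsilon_1,N_1>0$, depending only on $n$ and $q$, such that the following holds for every $\delta$-solution. If $B(r)\subset\cO$ is $\varepsilon_1$-flat, $\delta\le\gamma r$, and $E(r)+M(r)\le\varepsilon_1$, then
\[
E(\gamma r)\le\gamma^3E(r)+N_1F(r).
\]
\end{lemma}

\begin{proof}
Let $\gamma=16^{-J}$, with $J$ chosen below, and suppose that no $\varepsilon_1,N_1$ will do. After scaling and a rigid motion, we have $\delta_k$-solutions $u_k$, $\delta_k\le\gamma$, in domains $\Omega_k$ for which $B(1)=B(0,1)$ is $\frac1k$-flat, and
\[
E_k(1)+M_k(1)\to0,\qquad E_k(\gamma)>\gamma^3E_k(1)+kF_k(1).
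\]
In particular $E_k(1)>0$ and $F_k(1)/E_k(1)\to0$. Along a subsequence, $\Omega_k\cap B(1)$ converges to $B(1)\cap\{y_n>-c\}$ for some $c\in[0,1]$. Also $v_k=(u_k-[u_k]_1)/E_k(1)^{1/2}$ converges to some $v$, weakly in $H^1(B(1))$ and strongly in $L_2(B(1))$.

The drifts $u_k^{\delta_k}$ tend to zero in $L_2(B(3/4))$. Testing with solenoidal fields, we see that $v$ solves the homogeneous Stokes system in $B(3/4)\cap\{y_n>-c\}$. Moreover, $v$ is constant in $B(1)\cap\{y_n<-c\}$. The classical interior and flat boundary estimates for the Stokes system \cite[Chapter IV]{Ga} give $|\nabla v|\le N$ in $B(1/4)$, uniformly in $c$. Therefore
\[
\lim_{k\to\infty}A_k(\rho)/E_k(1)\le N\rho^4\qquad\text{for }\rho\le1/4.
\]

Put $\lambda_j=16^{4j}\limsup_kE_k(16^{-j})/E_k(1)$. For $0\le j<J$, apply \eqref{cacc} with $r=16^{-j-1}$, divide by $E_k(1)$, and let $k\to\infty$. The contributions of $F_k$ and of the last term vanish, and we get $\lambda_{j+1}\le N_2\lambda_j^{1/2}$ with $N_2\ge1$ independent of $j$ and $J$. Since $\lambda_0=1$, it follows that $\lambda_J\le N_2^2$. But $\lambda_J\ge1/\gamma$, a contradiction if $\gamma<N_2^{-2}$.
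\end{proof}

Define $\beta>0$ by $2+2\beta=\min\{5/2,\,6-2n/q\}$.

\begin{proposition}\label{morrey}
There is $\varepsilon_2=\varepsilon_2(n,q)\in(0,\frac1{20}]$ such that the following holds for every $\delta$-solution. If $B(x,2r)\subset\cO$ is $\varepsilon_2$-flat and $(E+M+F)(2r,x)\le\varepsilon_2$, then
\begin{equation}\label{mor}
E(\rho,x')\le N(\rho/r)^{2+2\beta}\qquad\text{for }x'\in\bar\Omega\cap B(x,r),\quad\delta<\rho\le r.
\end{equation}
\end{proposition}

\begin{proof}
Let $E_j,M_j,F_j$ be the quantities on $B(x',\gamma^jr)$. Then $E_0+M_0\le N\varepsilon_2$ and $F_j\le N\varepsilon_2\gamma^{(2+2\beta)j}$. As long as $E_j+M_j\le\varepsilon_1$ and $\delta\le\gamma^{j+1}r$, Lemma \ref{decay} and Poincar\'e's inequality give
\[
E_{j+1}\le\gamma^3E_j+N_1F_j,\qquad M_{j+1}^{1/2}\le\gamma M_j^{1/2}+NE_j^{1/2}.
\]
These recursions yield $E_j\le N\varepsilon_2\gamma^{(2+2\beta)j}$ and $M_j\le N\varepsilon_2$, with $N$ independent of $j$. For small $\varepsilon_2$ the condition $E_j+M_j\le\varepsilon_1$ thus persists, and \eqref{mor} follows.
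\end{proof}

If \eqref{mor} holds for all $0<\rho\le r$, then $u$ is $C^\beta$ near $x$ by Morrey's Dirichlet growth theorem. Centers outside $\bar\Omega$ cause no difficulty, since a ball that meets $\Omega$ lies in a ball of twice the radius centered in $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm1}]
In case (i), the inequality $M^{1/2}(r/2)\le\frac12M^{1/2}(r)+NE^{1/2}(r)$ shows that $\limsup_{r\to0}M(r)\le N\varepsilon_0$, while $F(r)\to0$. In case (ii), \eqref{lei} with a standard cutoff gives $(E+M)(r/2)\le N(C^{2/3}+C+D+F)(r)$. In both cases Proposition \ref{morrey} applies with $\delta=0$ if $\varepsilon_0$ is small.
\end{proof}

\subsubsection{Step 3.} We estimate the size of the singular set.

\begin{proposition}\label{size}
Let $(u_k,p_k)$ be $\delta_k$-solutions with the same $\Omega$, $\cO$, and $f$. Suppose that $\delta_k\to0$ and $u_k\rightharpoonup u$ in $H^1(\cO)$. Then the singular set $S$ of $u$ satisfies $\cH^{n-4,\alpha}(S)=0$ for all $0\le\alpha<2$.
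\end{proposition}

We begin with some reductions. Fix $\alpha\in(0,2)$, a compact set $K_0\subset\bar\Omega\cap\cO$, and an open set $\cO'$ with $K_0\subset\cO'\Subset\cO$. Define $a_k$ as $a$, with $1_{\cO'}\nabla u_k$ in place of $\nabla u$, and put
\[
m_k(y)=\sup_{\rho>0}a_k(y,\rho),\qquad\nu_k=m_k^2\,dy.
\]
Then $m_k\ge|\nabla u_k|$ a.e. in $\cO'$, and the masses $\nu_k(\bR^n)$ are bounded by the maximal theorem. We may assume that $\nu_k$ converges weakly-$*$ to a finite measure $\nu$.

By Vitali's covering lemma, the set of $x$ such that $\nu(B(x,r))>r^{n-4}|\log r|^\alpha$ for arbitrarily small $r$ has finite $\cH^{n-4,\alpha}$ measure. It is therefore null for every smaller exponent. Since $\alpha<2$ and $K_0$ are arbitrary, it suffices to prove $\cH^{n-4,\alpha}(K)=0$ for
\[
K=\{x\in S\cap K_0:\ \nu(B(x,r))\le r^{n-4}|\log r|^\alpha\text{ for all }r\le2r_0\}
\]
and all small $r_0$. We take $r_0<1/10$ so small that, for $x\in K_0$, the ball $B(x,2r_0)$ lies in $\cO'$ and is $\varepsilon_2$-flat, and $F(r_0,x)\le\varepsilon_2/2$. For the rest of this step, $N$ may also depend on $\alpha$, $r_0$, $\|f\|_{L_q}$ and $\sup_k\|u_k\|_{H^1}$.

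Let $L$ be large, and write $\cE(\rho)=\rho^{4-n}\nu_k(B(x,\rho))$. For all sufficiently large $k$, depending on $L$, we have $\delta_k\le e^{-2L}$ and
\begin{equation}\label{two}
\cE(\rho)\le NL^\alpha,\quad E_k(\rho)+M_k(\rho)\ge\varepsilon_2/2\qquad\text{for }x\in K,\ e^{-2L}\le\rho\le r_0.
\end{equation}
Indeed, if $x_k\in K$, $x_k\to x$ and $\rho_k\to\rho>0$, then $\limsup_k\nu_k(B(x_k,\rho_k))\le\nu(B(x_i,2\rho))$ for all large $i$. This gives the first bound. If the second failed along such a sequence, then \eqref{mor} would pass to the weak limit, and $x$ would be regular for $u$. This is impossible because $S\cap K_0$ is closed.

Fix such a $k$, and drop it from $u_k$, $E_k$, and $M_k$. Since $E+M>0$ in \eqref{two} at every point of $K$, we may assume that $m_k>0$ everywhere; the next proof shows in any case that $\nu_k\ne0$ if $K\neq\emptyset$. Define a length $\ell(y)$, independent of $x$, and its level sets by
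\[
W(y)=\int_0^{r_0/2}a_k(y,\rho)\,d\rho,\qquad\ell=\frac{W^3}{m_k^2},\qquad Z_t=\{L^{-3}t<\ell\le L^9t\}.
\]

\begin{lemma}\label{fresh}
If $L$ is large enough, then for every $x\in K$ and $t\in[e^{-2L},e^{-L}]$ there is $R\in[t,L^3t]$ such that
\[
R^{n-4}+\nu_k(B(x,10R))\le NL^{\alpha/2}\,\nu_k\big(B(x,2R)\cap Z_t\big).
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the maximum of $\cE(\rho)/\rho$ over $[t,r_0]$, attained at $\rho=r$, and put $\cE_*=\cE(r)=\Theta r$. Since $E\le\cE$, Poincar\'e's inequality gives $|[u]_\rho-[u]_{2\rho}|\le N(\Theta/\rho)^{1/2}$ for $t\le\rho\le r_0/2$. Summing, we find $M(\rho)\le N\Theta\rho+N\rho^2$ on $[t,r_0]$. The lower bound in \eqref{two} at $\rho=t$ then forces $\Theta t\ge1/N$. Consequently
\begin{equation}\label{good}
\cE(\rho)+M(\rho)\le N\Theta\rho\ \text{ on }[t,r_0],\qquad\frac1N\le\frac r{Nt}\le\cE_*\le NL^\alpha.
\end{equation}
In particular $r\le L^2t$ for large $L$.

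Let $\Lambda\ge2$. On $B(r)$, split the supremum defining $m_k$ into radii below $r$ and above $r$. The maximal theorem gives
\begin{align*}
\cE_*&\le NE(2r)+Nr^4\sup_{\rho\ge r}\rho^{-n}\int_{B(\rho)\cap\cO'}|\nabla u|^2\\
&\le N\Lambda^{n-4}E(\Lambda r)+N\Lambda^{-3}\cE_*+Nr^4 .
\end{align*}
In the second line we treated separately $\rho\le\Lambda r$, $\Lambda r\le\rho\le r_0$, and $\rho\ge r_0$. Fix $\Lambda$ with $N\Lambda^{-3}\le1/4$, and let $R=\Lambda r$. For large $L$ we have $R\le L^3t$ and
\begin{equation}\label{doub}
\cE_*\le NE(R),\qquad\cE(\rho)+M(\rho)\le N\cE_*\quad\text{for }t\le\rho\le16R.
\end{equation}

Apply Lemma \ref{flux} with radius $R$. We have $R|\bar u|\le NL^{\alpha/2}$, $m\le m_k$ and $w\le W$. Also $F(16R)\to0$ as $L\to\infty$, whereas $\cE_*\ge1/N$. Thus \eqref{hed}, \eqref{fluxineq}, \eqref{doub} and Young's inequality give
\begin{equation}\label{H}
R^{n-4}\cE_*\le N\int_GH,\qquad H:=L^{\alpha/2}R^{-2}w^2+R^{-1}w^3\le NL^{\alpha/2}m_k^2\ \text{ on }G.
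\end{equation}

We claim that
\begin{equation}\label{claim}
H\le NL^{-1}(R^{-4}+m_k^2)\qquad\text{a.e. on }G\setminus Z_t.
\end{equation}
Where $m_k\le L^{-1}R^{-2}$, this follows from the bound on $H$ in \eqref{H}. Suppose that $m_k(y)>L^{-1}R^{-2}$. By \eqref{good}, $a_k(y,\rho)\le N\Theta^{1/2}\rho^{-3/2}$ for $12R\le\rho\le r_0/2$. Hence $W\le w+NL/R$, and by \eqref{hed}
\[
W^3\le NLRm_k^2+NL^3R^{-3}\le NL^5Rm_k^2.
\]
So $\ell(y)\le L^9t$ for large $L$. If $y\notin Z_t$, we must then have $\ell(y)\le L^{-3}t$, and therefore $w^3\le L^{-3}Rm_k^2$. Together with the elementary inequality $w^2\le(LR)^{-2}+LRw^3$, this proves \eqref{claim}.

By \eqref{claim} and \eqref{doub}, $\int_{G\setminus Z_t}H\le NL^{-1}R^{n-4}\cE_*$. For large $L$ this term can be absorbed in \eqref{H}, which leaves
\[
R^{n-4}\cE_*\le NL^{\alpha/2}\nu_k(G\cap Z_t).
\]
The lemma follows from \eqref{doub} and $\cE_*\ge1/N$.
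\end{proof}

\begin{proof}[Proof of Proposition \ref{size}]
Let $t_j=e^{-L}L^{-12j}$ for $0\le j\le J:=\lfloor L/(12\log L)\rfloor$, and let $V_j$ be the open $t_j$-neighborhood of $K$. The sets $Z_{t_j}$ are pairwise disjoint.

For $1\le j\le J$, apply Lemma \ref{fresh} with $t=t_j$. The balls $B(x,2R)$, $x\in K$, cover $V_j$ and lie in $V_{j-1}$. By Vitali's lemma we can select disjoint balls $B(x_i,2R_i)$ among them so that the balls $B(x_i,10R_i)$ cover $V_j$. Summing over $i$ gives
\begin{equation}\label{hole}
\sum_iR_i^{n-4}+\nu_k(V_j)\le N_3L^{\alpha/2}\nu_k(V_{j-1}\cap Z_{t_j}).
\end{equation}
Let $P=\lceil2N_3L^{\alpha/2}\rceil$. Add \eqref{hole} over $j'<j\le j'+P$, using that the $V_j$ decrease and the $Z_{t_j}$ are disjoint. The result is $\nu_k(V_{j'+P})\le\frac12\nu_k(V_{j'})$ whenever $j'+P\le J$. Hence $\nu_k(V_{J-1})\le N2^{-J/P}$.

By \eqref{hole} with $j=J$, the set $K$ is covered by balls of radii $10R_i\in[e^{-2L},10L^3e^{-L}]$ with
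\[
\sum_i(10R_i)^{n-4}|\log(10R_i)|^\alpha\le NL^{3\alpha/2}\exp\Big(-\frac{L^{1-\alpha/2}}{N\log L}\Big).
\]
Since $\alpha<2$, letting $L\to\infty$ gives $\cH^{n-4,\alpha}(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm2} and \ref{thm3}]
Theorem \ref{thm2} is Proposition \ref{size} for a constant sequence with $\delta_k=0$.

For Theorem \ref{thm3}, let $\delta>0$. The drift $u^\delta$ is smooth and divergence free, so $\int(u^\delta\cdot\nabla u)\cdot u=0$. Galerkin's method thus gives a $\delta$-solution with $\|u\|_{H^1}\le N(\Omega)\|f\|_{L_2}$. Its pressure is in $L_2$ because $\nabla p\in H^{-1}(\Omega)$. Along some sequence $\delta_k\to0$, these solutions converge weakly in $H_0^1$ to some $u$, and both $u_k$ and $u_k^{\delta_k}$ converge to $u$ in $L_2$. Hence $u$ is a weak solution of \eqref{ns}, and Proposition \ref{size} applies.
\end{proof}

\section{Higher dimensions}\label{sec3}
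\subsection{Notation and Settings}
By adding dummy variables, it is enough to prove Theorem \ref{thm4}(i) for $n=8$ and (ii) for $n=7$. We treat both at once. Write $x=(X,y)$ with $X=(s,z)$, $1\le s\le2$, and $y\in\bR^6$, and consider
\begin{equation}\label{nst}
u_t+u\cdot\nabla u-\Delta u+\nabla p=f,\qquad\nabla\cdot u=0.
\end{equation}
In case (i) nothing depends on $t$, and we put $\zeta=z$. In case (ii) nothing depends on $z$, the $z$-components vanish, and we put $\zeta=t$.

Fix an interval $J=(\zeta_1,\zeta_2)\subset(0,1)$. For a parameter $0<\epsilon<1/2$ and $\zeta\in J$, let
\[
d=(\zeta-\zeta_1)(\zeta_2-\zeta),\qquad\rho=\epsilon e^{-1/d},\qquad\eta=s^{1/4}y/\rho.
\]
Let $\mathcal A$ be the algebra of polynomials in $\zeta$ and $1/d$. It is closed under differentiation and contains $\rho'/\rho$. In this section, constants $N$ may depend on $J$ and $l$, but not on $\epsilon$.

Let $\cS^k$ be the space of smooth radial functions $g$ on $\bR^6$ such that $|\nabla^ig(\eta)|\le N_i(1+|\eta|)^{k-i}$ for all $i$. The operator
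\[
Tg(y)=\int_0^1\tau^5g(\tau y)\,d\tau
\]
inverts $6+y\cdot\nabla$, commutes with dilations, and preserves $\cS^k$ for $k>-6$. For $j\ge-1$, let $\cU_j$ consist of the finite sums of terms
\begin{equation}\label{term}
\rho^{2j-2}a(\zeta)s^\mu g(\eta),\qquad a\in\mathcal A,\quad\mu\in\bR,\quad g\in\cS^{2j-3},
\end{equation}
with $a,\mu,g$ independent of $\epsilon$. The following rules are immediate:
\begin{itemize}
\item $\partial_s$, $\partial_\zeta$, $y\cdot\nabla_y$, and $T$ (acting in $y$) preserve $\cU_j$;
\item $\Delta_y\cU_j\subset\cU_{j-1}$ and $\cU_i\,\cU_j\subset\cU_{i+j-1}$ for $i,j\ge0$;
\item every $\Phi\in\cU_j$ satisfies
\begin{equation}\label{bound}
|\nabla_y^i\nabla_{s,\zeta}^{i'}\Phi|\le Nd^{-N}\rho\,(\rho+|y|)^{2j-3-i}.
\end{equation}
\end{itemize}

The profile of the jet is
\[
h(\eta)=16(1+|\eta|^2)^{-2},\qquad-\Delta h=\tfrac32h^2\ \text{ in }\bR^6.
\]
Linearization around the jet will lead to the operators
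\[
L_\mu g=-\Delta g-(\mu+\tfrac32)hg+(\mu-\tfrac32)(\eta\cdot\nabla h)Tg,\qquad\tilde L_\mu g=-\Delta g-\mu hg.
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{ode}
For $k\ge1$ and all $\mu$, both $L_\mu$ and $\tilde L_\mu$ map $\cS^k$ onto $\cS^{k-2}$. Moreover, $L_1$, $L_{-1}$ and $\tilde L_0$ map $\cS^{-1}$ onto $\cS^{-3}$.
\end{lemma}

\subsection{The proof}
\subsubsection{Step 1.} We construct a formal solution of \eqref{nst} with $f=0$. We look for $u=(U,y\phi)$, where $U=(U^1,U^2)$, $\phi$ and $p$ are radial in $y$. The field $u$ is divergence free if $\phi=-T(\nabla_X\cdot U)$. Since $y\phi$ is a gradient in $y$, we then have $\Delta_y(y\phi)=-\nabla_y(\nabla_X\cdot U)$.

Expand $U=\sum U_j$, $\phi=\sum\phi_j$, $p=\sum p_j$ over $j\ge0$, with $\phi_j=-T(\nabla_X\cdot U_j)$. Put $\cD_j=U_j\cdot\nabla_X+\phi_j\,y\cdot\nabla_y$. Collecting terms in the momentum equation leads to
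\begin{gather}
\sum_{i=0}^j\cD_iU_{j-i}-\Delta_yU_j+(\partial_t-\Delta_X)U_{j-1}+\nabla_Xp_{j-1}=0,\label{eqU}\\
\nabla_y(p_j+\nabla_X\cdot U_j)=-y\Big(\sum_{i=0}^j(\cD_i+\phi_i)\phi_{j-i}+(\partial_t-\Delta_X)\phi_{j-1}\Big),\label{eqp}
\end{gather}
where terms with index $-1$ are zero.

\begin{proposition}\label{formal}
The system \eqref{eqU}--\eqref{eqp} has a solution with $U_j,\phi_j,p_j\in\cU_j$ for all $j\ge0$, and
\[
U_0=\big(-\rho^{-2}s^{3/2}h(\eta),\,0\big),\qquad\phi_0=\tfrac14\rho^{-2}s^{1/2}h(\eta).
\]
\end{proposition}

\begin{proof}
We have $-\partial_sU_0^1=\rho^{-2}s^{1/2}(\frac32h+\frac14\eta\cdot\nabla h)=(6+y\cdot\nabla_y)\phi_0$, so $\phi_0$ is as required. Furthermore,
\begin{equation}\label{D0}
\cD_0\big(s^\mu g(\eta)\big)=-\mu\rho^{-2}s^{\mu+1/2}hg .
\end{equation}
Hence $\cD_0U_0^1=\frac32\rho^{-4}s^2h^2=\Delta_yU_0^1$, which is \eqref{eqU} for $j=0$.

Once $U_0,\dots,U_j$ are known, \eqref{eqp} can be solved. The expression in parentheses on its right lies in $\cU_{j-1}$. Each of its terms $\rho^{2j-4}as^\mu g(\eta)$ contributes $\rho^{2j-2}as^{\mu-1/2}P(\eta)$ to $p_j+\nabla_X\cdot U_j$, where $\nabla P=-\eta g$. Integrating from infinity if $j\le1$, and from the origin if $j\ge2$, gives $P\in\cS^{2j-3}$. Thus $p_j\in\cU_j$. For later use, note that every term of $p_0$ carries the power $s^{1/2}$.

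Now let $j\ge1$. Equation \eqref{eqU} states that
\begin{equation}\label{lin}
\cD_0U_j+\cD_jU_0-\Delta_yU_j
\end{equation}
equals a known element of $\cU_{j-1}$. If $U_j^2$ is the single term \eqref{term}, then by \eqref{D0} the second component of \eqref{lin} is $\rho^{2j-4}as^{\mu+1/2}\tilde L_\mu g$. If $U_j^1$ is the term \eqref{term}, it contributes
\[
-\rho^{2j-2}as^{\mu-1}\big(\tfrac14g+(\mu-\tfrac32)Tg\big)
\]
to $\phi_j$. A direct computation then shows that the first component of \eqref{lin} is
\begin{equation}\label{first}
\rho^{2j-4}as^{\mu+1/2}L_\mu g+U_j^2\partial_zU_0^1-(T\partial_zU_j^2)\,y\cdot\nabla_yU_0^1 .
\end{equation}
The last two terms lie in $\cU_{j-1}$. So we solve first for $U_j^2$ and then for $U_j^1$, term by term. For $j\ge2$ this is possible by the first part of Lemma \ref{ode}.

For $j=1$ we must track the powers of $s$. The source for $U_1^2$ is $-\partial_zp_0$, which carries $s^{1/2}$. It requires only $\tilde L_0$, and $U_1^2$ carries $s^0$. Among the sources for $U_1^1$, the terms $\partial_s^2U_0^1$ and $\partial_sp_0$ carry $s^{-1/2}$. The terms $\partial_tU_0^1$, $\partial_z^2U_0^1$ and the last two terms of \eqref{first} carry $s^{3/2}$. They require only $L_{-1}$ and $L_1$, so the second part of Lemma \ref{ode} applies. In case (ii) all sources for $U_j^2$ vanish, and we take $U_j^2=0$.
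\end{proof}

\subsubsection{Step 2.} We truncate the series to obtain one jet. Let $Q=\{(s,\zeta,y):1<s<2,\ |\zeta|<1,\ |y|<2\}$.

\begin{proposition}\label{block}
There is an absolute constant $N_0$ such that, for every $J$ and $l$, there is a suitable weak solution $(u,p)$ in $Q$ with force $f$, satisfying the local energy equality, with the following properties. The functions $u,p,f$ vanish for $\zeta\notin J$,
\[
\|f\|_{C^l(Q)}+\int_Q\big(|\nabla u|^2+|u|^3+|p|^{3/2}\big)+\sup_\zeta\iint|u|^2\,ds\,dy\le N_0|J|,
\]
and $u$ is essentially unbounded near every point with $\zeta\in\partial J$ and $y=0$.
\end{proposition}

\begin{proof}
Choose $k$ with $2k-3\ge l$. For $\zeta\in J$, let $U,\phi,p$ be the sums of the series over $j\le k$, let $u=(U,y\phi)$, and define $f$ by \eqref{nst}. By \eqref{eqU} and \eqref{eqp}, the $X$-components of $f$ are finite sums of elements of $\cU_j$ with $j\ge k$. The $y$-component is $y$ times such a sum. By \eqref{bound}, all derivatives of $f$ of order at most $l$ are bounded in $Q$ by $Nd^{-N}\rho$. This tends to zero at $\partial J$ and is at most $N\epsilon$. So the extension of $f$ by zero has $\|f\|_{C^l(Q)}\le N\epsilon$.

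Write $u=u_0+\tilde u$ with $u_0=(U_0,0)$. By \eqref{bound},
\begin{gather*}
|\tilde u|\le Nd^{-N}\rho(\rho+|y|)^{-2},\\
|u|+|p|+|\nabla u-\nabla_yu_0|\le Nd^{-N}\rho(\rho+|y|)^{-3}.
\end{gather*}
Integration over $\{|y|<2\}\subset\bR^6$ gives
\begin{equation}\label{slice}
\int\Big(|u|^2+|p|^{3/2}+|\tilde u|^3+|\nabla u-\nabla_yu_0|^2+|\tilde u|\big(|u|^2+|p|\big)\Big)\,dy\le Nd^{-N}\rho .
\end{equation}
For the leading part, the powers of $\rho$ cancel:
\[
\int_{\bR^6}\big(|u_0|^3+|\nabla_yu_0|^2\big)\,dy=s^3\int h^3\,d\eta+s^2\int|\nabla h|^2\,d\eta .
\]
These facts give the asserted bound when $\epsilon$ is small enough, depending on $J$ and $l$.

For $\zeta\in J$ the solution is smooth, so it satisfies the equations and the local energy equality there. Extend $u$ and $p$ by zero. Multiply any test function by a cutoff $\chi_\sigma(\zeta)\in C_0^\infty(J)$ that equals one at distance at least $\sigma$ from $\partial J$, with $|\chi_\sigma'|+|\chi_\sigma''|\le N\sigma^{-2}$. The $z$-component of $u$ is a component of $\tilde u$. Hence every term in which a derivative falls on $\chi_\sigma$ is bounded by
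\[
N\sigma^{-2}\int_{Q\cap\{\dist(\zeta,\partial J)<\sigma\}}\Big(|u|+|u|^2+|p|+|\tilde u|\big(|u|^2+|p|\big)\Big).
\]
By \eqref{slice} this tends to zero as $\sigma\to0$, because $\rho$ vanishes to infinite order at $\partial J$. Thus the weak spatial gradient of the extension is the extension of $\nabla u$, and the equations and the energy equality hold in all of $Q$.

Finally, $|u|\ge16\rho^{-2}-Nd^{-N}\rho^{-1}$ at $y=0$, and this tends to infinity as $\zeta\to\partial J$.
\end{proof}

\subsubsection{Step 3.} We superpose jets with disjoint supports.

\begin{proof}[Proof of Theorem \ref{thm4}]
Take a sequence $(\zeta_i^*,y_i)$ in $K\times B^6$ all of whose tails are dense. Since $K$ is closed and has empty interior, we can choose inductively open intervals $J_i\subset(\zeta_i^*,\zeta_i^*+1/i)\cap(0,1)$ whose closures are disjoint from $K$ and from one another. We take them so short that
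\begin{equation}\label{short}
N_0|J_i|\le\varepsilon2^{-i}\dist(J_i,K)^i .
\end{equation}
Translate the solution of Proposition \ref{block} for $J_i$ by $y_i$, and restrict it to $|y|<1$. Let $(u,p,f)$ be the sum of these solutions.

By \eqref{short} the series converge in the spaces that define suitability, the forces converge in $C^l$, and \eqref{small} holds. The supports are disjoint, so the nonlinear terms are additive too. Hence the sum satisfies the equations and the local energy equality. It vanishes for $\zeta\le0$.

The set of points near which $u$ is essentially unbounded is relatively closed. It contains all points with $\zeta\in\partial J_i$ and $y=y_i$. It therefore contains all points with $\zeta\in K$.

In case (i), a ball of radius $r$ centered at such a point meets only those jets for which $\dist(J_i,K)<r$. Given $j$, these all have $i\ge j$ once $r$ is small. By \eqref{short}, the integral of $|\nabla u|^2+|u|^3+|p|^{3/2}$ over the ball is then $O(r^j)$. Since $j$ is arbitrary, the last assertion of (i) follows.
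\end{proof}

\begin{remark}
For $n\ge8$, singularities also occur without any force. Write $x=(x_1,y)\in\bR\times\bR^{n-1}$ and $b=2(n-5)/(n-1)$. Direct substitution shows that
\[
u=\frac b{|y|^2}\big(-(n-3)x_1,\,y\big),\qquad p=\frac{(n-3)b-b^2/2}{|y|^2}
\]
solves \eqref{ns} with $f=0$ for $y\ne0$. Locally $u\in H^1\cap L_3$ and $p\in L_{3/2}$. A cutoff at $|y|=\sigma$ produces errors $O(\sigma^{n-7})$ in the equations and in the energy equality. So this is a suitable weak solution in any ball, and it is singular on the $x_1$-axis.
\end{remark}

\section*{Appendix}
\begin{proof}[Proof of Lemma \ref{ode}]
Each equation to be solved has the form
\[
\Delta g=\Phi[g]:=c_1hg+c_2(\eta\cdot\nabla h)Tg+g_*,\qquad g_*\in\cS^{k-2},
\]
with $k\ge1$ or $k=-1$. For radial $g$ it is equivalent to $\nabla g=\eta\,T\Phi[g]$. With $r=|\eta|$, this is the Volterra equation
\[
g(r)=g(0)+\int_0^rr'\,T\Phi[g](r')\,dr',
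\]
and
\[
|T\Phi[g](r)|\le N(1+r)^{-4}\sup_{r'\le r}|g(r')|+N(1+r)^{k-2}.
\]
By Picard iteration and Gronwall's inequality, for every value of $g(0)$ there is a global solution with $|g|\le N(1+r)^{\max\{k,0\}}$. Differentiating $\nabla g=\eta\,T\Phi[g]$ repeatedly shows that $g$ is smooth and that $|\nabla^ig|\le N_i(1+r)^{k-i}$ for $i\ge1$. This proves the first assertion.

For $k=-1$, the same bounds show that $g$ has a limit $g(\infty)$ and that $g-g(\infty)\in\cS^{-1}$. Let $g_0$ be the homogeneous solution with $g_0(0)=1$. If $g_0(\infty)\ne0$, subtracting a multiple of $g_0$ puts $g$ in $\cS^{-1}$. For $\tilde L_0$ we have $g_0=1$. It remains to prove that $g\in\cS^{-1}$ and $L_\mu g=0$ imply $g=0$ when $\mu=\pm1$.

Put $\lambda=\mu-\frac32$, $\sigma=|\eta|^2$, $\tau=1+\sigma$, and $\Psi=2\sigma^3Tg$. With primes denoting derivatives in $\sigma$,
\[
g=\sigma^{-2}\Psi',\quad\Delta g=4\sigma^{-2}(\sigma\Psi'''-\Psi''),\quad h=16\tau^{-2},\quad\eta\cdot\nabla h=-64\sigma\tau^{-3}.
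\]
Thus $L_\mu g=0$ reads
\[
\sigma\Psi'''-\Psi''+4(\lambda+3)\tau^{-2}\Psi'+8\lambda\tau^{-3}\Psi=0.
\]
Multiplying by $\tau^3$ and writing $\theta=\tau\,d/d\tau$, we obtain
\[
\tau\,\theta(\theta-1)(\theta-3)\Psi=(\theta+2)(\theta^2-5\theta-4\lambda)\Psi .
\]
The function $\Psi$ vanishes to third order at $\tau=1$, and $\theta^i\Psi=O(\tau^{5/2})$ at infinity. So $I(j)=\int_1^\infty\Psi\,\tau^{-j-1}\,d\tau$ converges for $j\ge3$. For $j\ge4$, multiply the equation by $\tau^{-j-1}$ and integrate by parts. There are no boundary terms, and we get
\[
(j-1)(j-2)(j-4)\,I(j-1)=(j+2)(j^2-5j-4\lambda)\,I(j).
\]
Here $-4\lambda$ equals $2$ or $10$, so $j^2-5j-4\lambda$ has no integer zeros. Starting from $j=4$, we conclude that $I(j)=0$ for all integers $j\ge4$. In the variable $\xi=1/\tau$, this says that the continuous function $\xi^3\Psi$ on $[0,1]$ is orthogonal to all polynomials. Hence $\Psi=0$ and $g=0$.
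\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} D. Albritton and H. Dong, Regularity properties of passive scalars with rough divergence-free drifts, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{BS} P. Bella and M. Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{CKN} L. Caffarelli, R. Kohn, and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier--Stokes equations, \emph{Comm. Pure Appl. Math.} 35 (1982).
\bibitem{CL} H. J. Choe and J. L. Lewis, On the singular set in the Navier--Stokes equations, \emph{J. Funct. Anal.} 175 (2000).
\bibitem{Cui} X. Cui, Local $\varepsilon$-regularity criteria for the five dimensional stationary Navier--Stokes equations, arXiv:2110.12600.
\bibitem{DG} H. Dong and X. Gu, Boundary partial regularity for the high dimensional Navier--Stokes equations, \emph{J. Funct. Anal.} 267 (2014); arXiv:1309.3348.
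\bibitem{DS} H. Dong and R. M. Strain, On partial regularity of steady-state solutions to the 6D Navier--Stokes equations, \emph{Indiana Univ. Math. J.} 61 (2012).
\bibitem{FR} J. Frehse and M. R\r{u}\v{z}i\v{c}ka, Existence of regular solutions to the steady Navier--Stokes equations in bounded six-dimensional domains, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 23 (1996).
\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{He} L. I. Hedberg, On certain convolution inequalities, \emph{Proc. Amer. Math. Soc.} 36 (1972).
\bibitem{Ka} K. Kang, On regularity of stationary Stokes and Navier--Stokes equations near boundary, \emph{J. Math. Fluid Mech.} 6 (2004).
\bibitem{LR} Z. Lei and X. Ren, Quantitative partial regularity of the Navier--Stokes equations and applications, \emph{Adv. Math.} 445 (2024); arXiv:2210.01783.
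\bibitem{LW} S. Li and W. Wang, Interior and boundary regularity criteria for the 6D steady Navier--Stokes equations, arXiv:2110.13791.
\bibitem{LiYu} S. Li and J. Yu, Single-scale regularity from Dirichlet energy for the five-dimensional stationary Navier--Stokes equations, arXiv:2611.09289.
\bibitem{LY} Y. Y. Li and Z. Yang, Regular solutions of the stationary Navier--Stokes equations on high dimensional Euclidean space, \emph{Comm. Math. Phys.} 394 (2022).
\bibitem{Lin} F. Lin, A new proof of the Caffarelli--Kohn--Nirenberg theorem, \emph{Comm. Pure Appl. Math.} 51 (1998).
\bibitem{LiuW} J. Liu and W. Wang, Boundary regularity criteria for the 6D steady Navier--Stokes and MHD equations, arXiv:1309.3158.
\bibitem{Sch} H. Schlichting, Laminare Strahlausbreitung, \emph{Z. Angew. Math. Mech.} 13 (1933).
\bibitem{St} M. Struwe, On partial regularity results for the Navier--Stokes equations, \emph{Comm. Pure Appl. Math.} 41 (1988).
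\bibitem{WY} W. Wang and G. Yang, Regular solutions of the stationary Navier--Stokes equations in arbitrarily high dimensions, arXiv:2609.24206.
\bibitem{Wo} J. Wolf, On the local regularity of suitable weak solutions to the generalized Navier--Stokes equations, \emph{Ann. Univ. Ferrara} 61 (2015).
\bibitem{Wu} B. Wu, Partially regular weak solutions of the stationary Navier--Stokes equations in dimension 6, arXiv:2111.06550.
\end{thebibliography}

\end{document}
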